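\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\disk}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The size of limbs]{The size of the limbs of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

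\begin{abstract}
Milnor conjectured that the $p/q$-limb of the Mandelbrot set has diameter $O(1/q^2)$. We prove this for fractions with bounded partial quotients, together with the matching lower bound. We also prove that the diameter is $q^{-2+o(1)}$ for a set of fractions of density one.
\end{abstract}

\maketitle

\section{Introduction}

The Mandelbrot set $\MM$ is the union of its closed main hyperbolic component and of the limbs $\LL_{p/q}$ attached to it. The topological type of a limb depends only on the denominator: Branner and Fagella \cite{BF} constructed homeomorphisms between $\LL_{p/q}$ and $\LL_{p'/q}$, and Dudko and Schleicher \cite{DS} found homeomorphisms that preserve periods.

The size of a limb is much less well understood. The inequality of Pommerenke, Levin, and Yoccoz \cite{Po,Le,Hu} gives $\diam\LL_{p/q}=O(1/q)$. This estimate is one of the foundations of Yoccoz's work on local connectivity of $\MM$, on which \cite{DS} relies in turn. Milnor \cite{Mi1} conjectured that it can be improved to $O(1/q^2)$.

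Kapiamba \cite{Ka1,Ka2} used parabolic implosion to prove the conjecture for fractions whose continued fraction has bounded \emph{length}. These limbs accumulate only at parabolic parameters. Near Siegel parameters of periodic type, pacman renormalization gives scaling laws for the centers of satellite components \cite{DLS} and for certain small copies of $\MM$ \cite{DL1}, but it does not control entire limbs. To our knowledge, the conjecture was not known for any sequence of limbs converging to an irrational point of the main cardioid, not even for the Fibonacci limbs.

We say that a number in $(0,1)$ has \emph{type $A$} if it has a continued fraction expansion, finite or infinite, with all partial quotients at most $A$.

\begin{maintheorem}
For every $A$ there is a constant $C$ such that all fractions $p/q$ of type $A$ satisfy
\[
\frac1{Cq^2}\le\diam\LL_{p/q}\le\frac C{q^2}.
\]
\end{maintheorem}

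At the price of a logarithm, the dependence on $A$ is very mild. This determines the exponent for almost all limbs.

\begin{theorem}\label{th:most}
There is an absolute constant $C$ such that for all $A$ and all $p/q$ of type $A$,
\[
e^{-(2+\log A)^C}\le q^2\diam\LL_{p/q}\le e^{(2+\log A)^C}(\log q)^6 .
\]
In particular, $\diam\LL_{p/q}=q^{-2+o(1)}$ for all but a proportion $O(1/\log Q)$ of the fractions with $q\le Q$, as $Q\to\infty$.
\end{theorem}

The classical inequality is a length--area estimate in the quotient torus of a repelling fixed point. One period of an external ray is cut into $q$ pieces with essentially disjoint neighborhoods; if $M$ pieces were enough, the bound would be $M/q^2$. Our strategy is to use much longer pieces.

Consider a parameter at distance $1/T^2$ from a Siegel parameter, and put $K=q/T$. We show that the geometry of the rays of the Siegel polynomial persists for about $T$ iterations. This suggests cutting the period into $K$ pieces. However, we know nothing about the critical orbit after time $T$, and it may obstruct their pullbacks. We bisect the obstructed pieces repeatedly and prove that only $O(K^{3/2})$ pieces result. The length--area estimate then gives $K^2=O(K^{3/2})$, so $K$ is bounded. No renormalization operator is used.

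\subsection*{Outline of the paper.}
Section~\ref{sec:M} fixes notation and reviews wakes, rotation angles, and the classical inequality. In Section~\ref{sec:escape} we bound the multiplier of a fixed point from below in terms of the escape time of the critical point. This gives the persistence just mentioned, as well as the lower bounds in both theorems. Section~\ref{sec:siegel} describes the rays that land on a Siegel disk. The Main Theorem is proved in Section~\ref{sec:proof}, and Theorem~\ref{th:most} in Section~\ref{sec:general}.

\section{The Mandelbrot set}\label{sec:M}

General references for this section are \cite{DH,Mi2,BS}. Hyperbolic metrics have curvature $-1$, and $\|x\|$ is the distance from $x$ to $\ZZ$.

\subsubsection*{Rays and levels}
Let $f(z)=z^2+c$, let $c_k=f^k(0)$, and let $G$ be the Green function of $f$. The \emph{level} of a point is $\ell=-\log_2G\in(-\infty,\infty]$, so that $\ell\circ f=\ell-1$. We write
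\[
m=m(c)=\ell(c),\qquad V_t=\{\ell>t\}.
\]
The B\"ottcher coordinate is conformal on $\{\ell<m+1\}$, and $V_t$ is a Jordan domain for $t<m+1$. On a dynamic ray $R$ we denote by $R(t)$ the point of level $t$, and by $R[t,t']$ the segment between two levels. Parameter rays are parametrized by $m$.

In $\CC\sm\MM$, and in the complement of a connected filled Julia set, a segment $R[t,t+1]$ has hyperbolic length $\log2$. An equipotential arc of level $t$ and angular width $w$ has length $2\pi w2^t$.

\subsubsection*{Limbs and wakes}
For $\theta\in\CC$ put $\lambda=e^{2\pi i\theta}$ and $c(\theta)=\lambda/2-\lambda^2/4$. Then $\alpha=\lambda/2$ is a fixed point with multiplier $\lambda$. Outside of the closed main component and of $[1/4,\infty)$ there is a holomorphic inverse $\theta(c)$ with
\[
\re\lambda<1,\qquad 0<\re\theta<1,\qquad \im\theta<0 .
\]
For $\beta\in(0,1)$ put
\begin{equation}\label{eq:stair}
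\vartheta(\beta)=\sum_{0<p/q<\beta}\frac1{2^q-1}.
\end{equation}
The parameter rays at angles $\vartheta(p/q)$ and $\vartheta(p/q)+1/(2^q-1)$ land at $c(p/q)$. They bound the \emph{$p/q$-wake}, whose closure intersects $\MM$ in $\LL_{p/q}$.

\subsubsection*{Constants and distortion}
Fix $A\ge1$. We call a positive quantity \emph{log-moderate} if it is at most $(2+\log A)^C$, and \emph{moderate} if it is at most $\exp((2+\log A)^C)$, where $C$ is absolute. We write $X\lesssim Y$ if $X/Y$ is moderate, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The notation $O_A(\cdot)$ allows arbitrary dependence on $A$. For the Main Theorem, all of these may be read as ``bounded in terms of $A$''.

A $D$-quasiconformal homeomorphism of $\CC$ turns a ratio $|z_1-z_0|/|z_2-z_0|=t$ into a ratio of at most $e^{O(D)}\max(t^D,t^{1/D})$. So if $D$ is log-moderate, then moderate ratios stay moderate. A $D$-quasiconformal map between hyperbolic disks is a quasi-isometry with constants $O(D)$, and it sends geodesics to within distance $O(D^{O(1)})$ of geodesics.

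We also use the following standard fact \cite{CJY}.

\begin{lemma}\label{lem:degree}
Let $g\colon U\to N$ be a proper holomorphic map of degree at most $d$ between hyperbolic disks. If $E\subset U$ is connected and $g(E)$ has hyperbolic diameter at most $r$, then $E$ has hyperbolic diameter at most $C(d,r)$, where $C(d,r)\to0$ as $r\to0$.
\end{lemma}

\subsubsection*{Rotation angles}
For $x\in\RR/\ZZ$, let $\sigma_\beta(x)$ be the angle with binary digits $d_0d_1\dots$, where $d_i=1$ exactly when $x+i\beta\in[1-\beta,1)$ modulo $1$. Then $2\sigma_\beta(x)=\sigma_\beta(x+\beta)$. Two points give the same first $n$ digits if and only if they lie in the same arc of the partition of $\RR/\ZZ$ by $0,-\beta,\dots,-n\beta$.

If $\beta$ is irrational of type $A$, then $\|i\beta\|\gtrsim1/i$ for $i\ge1$, and these arcs have length $\asymp1/n$. If $\beta=p/q$ has type $A$, then $\|i\beta\|\gtrsim1/i$ for $0<i<q$, and the arcs have length $\asymp1/\min(n,q)$.

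For $j\in\ZZ$ let $R_j$ be the dynamic ray at angle $\sigma_{p/q}(jp/q)$, so that $f(R_j)=R_{j+1}$ and $R_{j+q}=R_j$. For parameters in the $p/q$-wake these rays land at $\alpha$. None of their angles lies strictly between the two angles of the wake.

Let $p/q$ be a convergent of an irrational $\varphi$ of type $A$, and suppose that $q/n$ exceeds a suitable moderate constant. Since $|\varphi-p/q|<q^{-2}$, the partition points for $\varphi$ and for $p/q$ have the same cyclic order. Hence for every $j$ there is an $x$ such that
\begin{equation}\label{eq:digits}
\|x-jp/q\|\lesssim1/n,\qquad \sigma_\varphi(x)\text{ and }\sigma_{p/q}(jp/q)\text{ share $n$ initial digits.}
\end{equation}

\subsubsection*{The quotient torus}
A \emph{test parameter} for $p/q$ is a parameter $c\notin\MM$ in the $p/q$-wake with $m\ge q$ whose external angle has distance at least $2^{-m-2}$ from the two angles of the wake.

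Fix a test parameter and let $\theta=\theta(c)$. Let $F(w)$ be the value at $e^{2\pi iw}$ of the entire linearizing map of $\alpha$. Thus
\[
F(w+1)=F(w),\qquad F(w+\theta)=f(F(w)),
\]
and $F(w)\to\alpha$ as $\im w\to+\infty$. The torus $\CC/(\ZZ+\theta\ZZ)$ has area $|\im\theta|$. The rays $R_j$ lift under $F$ to curves $\Gamma_j$ that tend to $+i\infty$ and satisfy
\begin{equation}\label{eq:lifts}
\Gamma_{j+1}(t-1)=\Gamma_j(t)+\theta,\qquad\Gamma_j(t+q)=\Gamma_j(t)-(q\theta-p).
\end{equation}
We need the argument of Pommerenke, Levin, and Yoccoz in the following form.

\begin{lemma}\label{lem:PLY}
For a test parameter,
\[
\sum_{t=1}^q\bigl(\diam\Gamma_0[t,t+1]\bigr)^2=O(|\im\theta|).
\]
In particular, $|\theta-p/q|=O(1/q)$.
\end{lemma}

\begin{proof}
Consider the strip of points of level $t\in(0,m+1)$ whose angle is within $2^{-t-3}$ of that of $R_j$. These strips avoid $c$, so they extend by pullback to all positive levels, and their ends shrink to $\alpha$. They are disjoint at levels in $(q-1,q]$, hence at all larger levels. So they define an embedded annulus around the projection of $\Gamma_0$ to the torus. In this annulus the $q$ segments have neighborhoods of fixed conformal shape with bounded overlap. The first claim follows from the Koebe theorem. Cauchy--Schwarz then gives $|q\theta-p|^2=O(q|\im\theta|)$, which implies the second.
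\end{proof}

\section{Escape times and multipliers}\label{sec:escape}

If the critical point escapes, or is periodic with period at least $2$, then both fixed points are repelling. We need a quantitative form of this fact.

\begin{theorem}\label{th:escape}
There is an absolute $\delta>0$ with the following property. Let $n\ge1$, and suppose that either $m(c)\le n$, or the critical point is periodic with period in $[2,n]$. Then the multiplier $\lambda$ of any fixed point $\alpha$ satisfies $\log|\lambda|\ge\delta/n^2$.
\end{theorem}

\begin{proof}
We may assume that $\eta=\log|\lambda|\in(0,1]$; in particular, $c$ is bounded. Let $X=\CC\sm\{c_1,c_2,\dots\}$ and $X'=f^{-1}(X)\subset X$, each with its own hyperbolic metric. Let $r$ be the injectivity radius of $X$ at $\alpha$.

We claim that $e^r=O(n)$. In the periodic case this holds because $X$ has area $O(n)$. In the escaping case, take the core equipotential of an annulus between two consecutive postcritical levels. We can choose it with level bounded below, with hyperbolic length less than $1/10$, and surrounding at least two punctures. It surrounds $n+O(1)$ punctures, so by Gauss--Bonnet and the collar lemma it bounds a region of area $O(n)$. On the ball of radius $r-1$ about $\alpha$ the injectivity radius is at least $1$. Hence this ball lies in the region, and the claim follows.

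It remains to bound $\eta e^{2r}$ from below. Let $\pi\colon(\disk,0)\to(X,\alpha)$ be a universal covering. Since $f\colon X'\to X$ is a covering, there are a covering $g\colon(\disk,0)\to(X',\alpha)$ and a holomorphic map $h\colon(\disk,0)\to(\disk,0)$ with
\[
f\circ g=\pi,\qquad\pi\circ h=g,\qquad|h'(0)|=e^{-\eta}.
\]
Let $\Delta_R\subset\disk$ be the hyperbolic disk of radius $R$ about $0$. We show that
\begin{equation}\label{eq:loss}
\int_{\Delta_R}\bigl(1-\|Dh\|^2\bigr)=O(\eta e^{2R}),
\end{equation}
where norm and area are hyperbolic. Let $a(s)$ be the same integral over $\{|z|<s\}$. The mean of $\log|h|$ over $|z|=s$ is at least $\log s-\eta$, and $u\mapsto-\log(1-e^{2u})$ is convex and increasing. Green's formula and Jensen's inequality therefore give
\[
\int_0^s\frac{a(u)}u\,du=\int_0^{2\pi}\log\frac{1-|h(se^{it})|^2}{1-s^2}\,dt
\le2\pi\log\frac{1-s^2e^{-2\eta}}{1-s^2}\le\frac{4\pi\eta}{1-s^2}.
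\]
As $a$ is nonnegative and increasing, $a(s)=O(\eta/(1-s)^2)$. This is \eqref{eq:loss}.

Choose distinct $z_1,z_2\in\partial\Delta_r$ with $\pi(z_1)=\pi(z_2)$. Suppose first that $g(z_1)=g(z_2)$. The points $h(z_i)$ lie in $\Delta_r$, where $\pi$ is injective, so $h(z_1)=h(z_2)$. By Landau's theorem, $h$ is injective on $|z|<e^{-\eta}/(1+\sqrt{1-e^{-2\eta}})$. Hence $e^{-r}=O(\sqrt\eta)$.

Now suppose that $g(z_1)\ne g(z_2)$. Put $B=\pi(\Delta_{r+2})$ and $B'=g(\Delta_{r+2})\subset B$, and let $B_0\subset B$ be the ball of radius $2$ about $\pi(z_1)$. The local isometry $f\colon X'\to X$ maps $B'$ onto $B$. By lifting paths from $g(z_1)$ and from $g(z_2)$, we see that it covers $B_0$ twice. Therefore
\begin{equation}\label{eq:overlap}
\area_X B_0\le\area_{X'}B'-\area_XB\le\area_{X'}B'-\area_XB' .
\end{equation}
If $r\ge1$, then the left side is bounded below, and the right side is $O(\eta e^{2r})$ by \eqref{eq:loss}.

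If $r<1$, then $B_0$ contains the unit ball about $\alpha$, so it has a definite fraction of the area of $B$ by volume comparison. Since $\|Dh\|=1-O(\eta)$ on $\Delta_3$, the right side of \eqref{eq:overlap} is $O(\eta)\area_XB$ for small $\eta$. So $\eta$ is bounded below.
\end{proof}

\begin{corollary}\label{cor:lower}
Every limb satisfies $\diam\LL_{p/q}\ge\delta\,(1-\cos(2\pi p/q))/(4q^2)$.
\end{corollary}

\begin{proof}
Let $\lambda_0$ and $\lambda_1$ be the multipliers of $\alpha$ at the root of the limb and at its center of period $q$. These two parameters have distance $|\lambda_1-\lambda_0|\,|2-\lambda_0-\lambda_1|/4$. We have $|\lambda_1|-1\ge\delta/q^2$ and $\re\lambda_1<1$.
\end{proof}

A fraction of type $A$ has distance at least $1/(A+2)$ from $\ZZ$. So the lower bounds in the Main Theorem and in Theorem~\ref{th:most} are proved.

\section{Rays of Siegel polynomials}\label{sec:siegel}

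In this section $\varphi$ is irrational of type $A$ and $c=c(\varphi)$. Let $Z$ be the closed Siegel disk, and give $\Omega=\CC\sm Z$ its hyperbolic metric. We rely on two known results.

\begin{theorem}\label{th:siegel}
\begin{enumerate}
\item There is a homeomorphism $\psi$ of $\CC$, quasiconformal with dilatation $O((1+\log A)^2)$, that conjugates $f|Z$ to the rotation of $\overline\disk$ by $\varphi$ and sends the critical point to $1$.
\item The Julia set is locally connected, and the ray at angle $\sigma_\varphi(x)$ lands at $\psi^{-1}(e^{2\pi ix})$.
\end{enumerate}
\end{theorem}

Part (1) is the Douady--Ghys surgery \cite{Do}, based on the real bounds of Herman and \'Swi\c atek. The estimate for the dilatation comes from Yoccoz's extension of the linearizing map of a critical circle map, see \cite[Appendix]{PZ}; its constant depends only on the real bounds, which are uniform in the compact family of Blaschke products used in the surgery. For the Main Theorem, any bound in terms of $A$ suffices. For part (2) see \cite{Pe} and \cite{BS,YZ}.

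We call the rays in (2) \emph{Siegel rays}. Write $\psi(z)=\exp(y(z)+2\pi ix(z))$ and call $y$ the \emph{height}. Let $B(x,r)$ be the preimage under $\psi$ of the disk of radius $r$ about $e^{2\pi ix}$. The next two lemmas follow ideas of McMullen \cite{Mc}.

\begin{lemma}\label{lem:rot}
There is a moderate $H_0$ such that for $s\ge1$ and $r\le1/(H_0s)$, the component $U$ of $f^{-s}(B(x+s\varphi,r))$ containing $\psi^{-1}(e^{2\pi ix})$ is mapped with degree at most $2$ and satisfies
\[
B(x,r/H_0)\subset U\subset B(x,H_0r).
\]
Consequently, whenever $f^s(z)\in\Omega$,
\begin{equation}\label{eq:low}
y(z)\gtrsim\min\bigl(y(f^s(z)),1/s\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The disk $B(x+s\varphi,2r)$ contains at most one of $c_1,\dots,c_s$, so its pullback has degree at most $2$. By Lemma~\ref{lem:degree} and the Koebe theorem, $U$ lies between two round disks of comparable radii centered at $\psi^{-1}(e^{2\pi ix})$. By the Schwarz lemma, these radii are comparable to the diameter of the arc of $\partial Z$ that is mapped onto $\partial Z\cap B(x+s\varphi,r)$. The image of this arc under $\psi$ has length $\asymp r$. Now apply quasisymmetry of $\psi$.
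\end{proof}

\begin{lemma}\label{lem:expand}
If $1/s\lesssim y(z)\lesssim1$ and $f^s(z)\in\Omega$, then $\|Df^s(z)\|-1\gtrsim1$.
\end{lemma}

\begin{proof}
The map $f^s\colon f^{-s}(\Omega)\to\Omega$ is a covering. At a point within distance $d$ of $\Omega\sm f^{-s}(\Omega)$, the hyperbolic metric of $f^{-s}(\Omega)$ exceeds that of $\Omega$ by a factor of at least $1+\mathrm{const}\cdot e^{-2d}$; this follows by comparison with a punctured disk. So it suffices to find a point of $\Omega\cap f^{-s}(Z)$ at log-moderate distance from $z$.

Let $r=\min(1,\max(y(z),1/s))$. There is a $k\in[1,1/r]$ such that $x=(1-k)\varphi$ satisfies $\|x-x(z)\|\lesssim r$. Apply Lemma~\ref{lem:rot} to $f^k$ and to the disk $B(\varphi,r/H_0)$ around the critical value. The degree is $2$, and $f^k$ is injective on $Z$. So the point of this disk with argument $\varphi$ and $|\psi|=1-r/(2H_0)$ has a preimage $w\in U\sm Z$. By the Schwarz lemma, a hyperbolic ball in $U$ of radius $\gtrsim1$ about $w$ is mapped into the interior of $Z$. This ball is disjoint from $Z$. Thus $y(w)\asymp r$ and $\|x(w)-x(z)\|\lesssim r$, as required.
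\end{proof}

\begin{proposition}\label{prop:rays}
There is a $\kappa=\kappa(A)>0$ such that every Siegel ray $R$, with angle $\sigma_\varphi(x)$, satisfies for $t\ge L\ge1$
\begin{gather}
y(R(t))\asymp1/t,\qquad\|x(R(t))-x\|\lesssim1/t,\label{eq:pos}\\
\diam\psi(R[t,t+L])=O_A\bigl((L/t)^\kappa/t\bigr).\label{eq:small}
\end{gather}
\end{proposition}

\begin{proof}
Points of level in $[0,2]$ have height $\asymp1$, so \eqref{eq:low} gives $y(R(t))\gtrsim1/t$. We work in the universal cover of $\Omega$, with coordinates $x\in\RR$ and $y>0$. The inverse branches of $f$ lift to holomorphic self-maps of this cover. Let $D(t)$ be the supremum, over all lifted Siegel rays, of the hyperbolic distance from $R(t)$ to the point of height $1/t$ above the landing point. We prove \eqref{eq:pos} by showing that $D(t)$ is log-moderate, uniformly in $t$.

We first bound the winding of the rays. Let $\omega$ be the supremum of the differences in $x$ between $R(1)$ and the landing point of $R$. It is finite by local connectivity. The tail of $f(R)$ from level $1$ is homotopic to a concatenation of three paths: a number of full turns along the equipotential, which exceeds $\omega$ by at most a moderate amount; a path of log-moderate length; and a vertical segment of height $1/(10H_0)$. Under pullback the turns become half-turns. The other two paths contribute a moderate change in $x$, by the Schwarz lemma and Lemma~\ref{lem:rot}, and so does $R[1,2]$. Hence $\omega-\omega/2$ is moderate. It follows that $D(t)$ is log-moderate for $t\le t_1$, for any given moderate $t_1$.

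Let $t>t_1$ and $s=\lfloor t/2\rfloor$. Let $a_0=f^s(R(t))$, and let $b_0$ be the point of height $1/(10H_0t)$ above the landing point of $f^s(R)$. For $0\le u\le s$ let $a_u,b_u$ be their $u$-th pullbacks along the orbit of $R$. The distance $d_u$ between $a_u$ and $b_u$ is non-increasing. Apply Lemma~\ref{lem:rot} to the vertical segment below $b_0$. It shows that $b_u$ stays at log-moderate distance from the point of height $1/t$ above the landing point of the ray through $a_u$.

Let $\Lambda$ be a large moderate constant; the implied constants in this paragraph do not depend on it. Since $y(a_u)\gtrsim1/t$, there is a log-moderate $D_0$, depending on $\Lambda$, such that $d_u\ge D_0$ forces the geodesic from $b_u$ to $a_u$ to reach height $\Lambda/t$. The geodesic then contains a unit segment at heights $\asymp\Lambda/t$, and these are at most $1$ if $t_1$ is large. Pull back by $v=\lceil t/\Lambda\rceil$ steps. By \eqref{eq:low} and Lemma~\ref{lem:expand}, the unit segment loses length $\gtrsim1$. So $d_u-d_{u+v}\gtrsim1$ whenever $d_u\ge D_0$ and $u+v\le s$. Therefore either $d_s\le D_0$ or $d_0-d_s\gtrsim\Lambda$.

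We fix $\Lambda$ so that this gain exceeds the log-moderate errors at $b_0$ and $b_s$. Then $D(t)\le\max(D_1,D(t-s))$ with $D_1$ log-moderate, and \eqref{eq:pos} follows by induction.

The segment $R[t,t+L]$ is a pullback, by $s=\lfloor t-L\rfloor$ steps, of a segment of a Siegel ray with levels in $[L,3L]$. In the universal cover, any two points of the latter segment are joined by a geodesic of length $O_A(1)$ at heights $\asymp1/L$. By \eqref{eq:low} and Lemma~\ref{lem:expand}, the pullbacks of this geodesic shrink by a definite factor between times $u$ and $2u$, for all $u\ge L$. So $R[t,t+L]$ has hyperbolic diameter $O_A((L/t)^{\kappa'})$ for some $\kappa'>0$. This gives \eqref{eq:small}.
\end{proof}

\section{Proof of the limb theorem}\label{sec:proof}

We prove the upper bound of the Main Theorem in a stronger form, which places no restriction on $p/q$.

\begin{theorem}\label{th:limbs}
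Let $\varphi$ be irrational of type $A$. Every limb $\LL_{p/q}$ with $|p/q-\varphi|\le\eps$ lies within distance $O_A(\eps)$ of $c(\varphi)$.
\end{theorem}

The Main Theorem follows: for $p/q=[0;a_1,\dots,a_k]$ of type $A$, take $\varphi=[0;a_1,\dots,a_k,1,1,\dots]$ and $\eps=q^{-2}$.

We will surround the limbs by curves that stay close to test parameters. The main work is the following estimate.

\begin{proposition}\label{prop:main}
Let $p/q$ be a convergent of an irrational $\varphi$ of type $A$, and let $c$ be a test parameter for $p/q$ with $m\le(A+1)q$. Then $|\theta(c)-\varphi|=O_A(q^{-2})$.
\end{proposition}

The proof takes six steps. Since $\theta=\theta(c)$ is bounded, we may assume that $q$ exceeds any given moderate constant.

\subsection*{Step 1: Persistence of the Siegel geometry}
Put $\eps=|\theta-\varphi|+q^{-2}$. By Lemma~\ref{lem:PLY}, $\eps=O(1/q)$. Choose an integer $T\asymp\eps^{-1/2}$, small enough that \eqref{eq:digits} holds with $n=4T\le q$, and that $m(c(\theta'))>4T$ whenever $|\theta'-\varphi|<2\eps$. The latter is possible by Theorem~\ref{th:escape}. We may assume that $T$ exceeds any given moderate constant. Put
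\[
K=q/T,\qquad\text{so that}\qquad q^2\eps\asymp K^2 .
\]

Over the disk $|\theta'-\varphi|<2\eps$, the set $\{\ell\le2T\}\cup\{\alpha\}$ moves holomorphically, preserving B\"ottcher coordinates. By \cite{Sl}, the motion from $\varphi$ to $\theta$ extends to a $3$-quasiconformal homeomorphism $\Phi$ of $\CC$. From now on we work in the dynamical plane of $c$. We put $\Psi=\psi\circ\Phi^{-1}$ and define $x$ and $y$ by $\Psi=\exp(y+2\pi ix)$. Note that $\Psi(\alpha)=0$.

At levels up to $2T$, two rays of the Siegel polynomial whose angles share $4T$ digits are at hyperbolic distance $O(2^{-2T})$. So \eqref{eq:digits} and Proposition~\ref{prop:rays} give a moderate $H\ge1$ such that
\begin{equation}\label{eq:pos2}
\frac1{Ht}\le y(R_j(t))\le\frac Ht,\qquad\|x(R_j(t))-jp/q\|\le\frac Ht
\end{equation}
for $1\le t\le2T$. They also give, for $1\le L\le t$ and $t+L\le2T$,
\begin{equation}\label{eq:small2}
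\diam\Psi(R_j[t,t+L])=O_A\bigl((L/t)^\kappa/t\bigr).
\end{equation}
Moreover,
\begin{equation}\label{eq:orbit}
y(c_k)\lesssim1/T\qquad\text{for }1\le k\le2T .
\end{equation}
To see this, consider a ray of the Siegel polynomial that lands at its $k$-th postcritical point. By \eqref{eq:pos}, this ray contains points $z_1,z_2$, with levels $\asymp T$ and at most $2T$, such that $y(z_2)\ge2y(z_1)$. Let them follow the motion. The holomorphic function $(c_k-z_1)/(z_2-z_1)$ of $\theta'$ omits $0$ and $1$, because $\ell(c_k)>2T$. Its modulus is moderate at $\varphi$, hence also at $\theta$ by Schottky's theorem. Quasisymmetry of $\Psi$ gives \eqref{eq:orbit}.

\subsection*{Step 2: Pieces, hits, and returns}
We use lengths $L_n=2^{-n}L_0$ for $0\le n\le n_*$. They are powers of two, with $L_0\asymp T$ and with $L_{n_*}$ moderate. A \emph{piece} of \emph{depth} $n$ is a pair $(L,j)$ with $L=L_n$; it stands for the segment $R_j[L,2L]$. Pieces of depth $n_*$ are called \emph{terminal}.

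Let $x_0$ be a multiple of $1/L$ nearest to $jp/q$ in $\RR/\ZZ$. For $a=2,4,8$, the inequalities
\[
\frac1{2aHL}<y<\frac{aH}L,\qquad\|x-x_0\|<\frac{aH}L
\]
define three nested domains $N^-\subset N\subset N^+$. We call $N=N(L,j)$ the \emph{box} of the piece. By \eqref{eq:pos2}, the segment $R_j[L,2L]$ lies in $N^-$, with a margin $\gtrsim1/L$ in the coordinate $\Psi$. The set $N^-$ has log-moderate hyperbolic diameter in $N$, and so has $N$ in $N^+$.

We take $L_{n_*}$ and $T/L_0$ to be sufficiently large moderate constants. In particular, $N^+$ is simply connected and lies in $V_1$; it contains no $c_k$ with $k\le2T$, by \eqref{eq:orbit}; and $8H^2L_0\le T$.

For $s\ge0$ let $N^s=N^s(L,j)$ be the component of $f^{-s}(N)$ that contains $R_{j-s}(L+s)$. It is simply connected and lies in $V_s$. The piece is \emph{hit at time $u$} if $c\in N^u$. If it is hit $h$ times before time $s$, then $f^s\colon N^s\to N$ has degree $2^h$. A hit at time $u$ implies $c_{u+1}\in N$, so $T<u\le m$.

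Let $s\le T$ and $t=L+s$. Then $N^+$ pulls back univalently. The ray $R_j$ leaves $N$ before level $8H^2L$. By the Koebe theorem and quasisymmetry, $\Psi(N^s)$ is comparable in size to the image under $\Psi$ of the pullback of the arc from $R_j(L)$ to the first exit point. This pullback lies in $R_{j-s}[t,t+8H^2L]$. So \eqref{eq:pos2} and \eqref{eq:small2} give
\begin{equation}\label{eq:box}
\diam\Psi(N^s)\lesssim1/t\qquad\text{and}\qquad\diam\Psi(N^s)=O_A\bigl((L/t)^\kappa/t\bigr).
\end{equation}
Comparing heights, we find a moderate $b$ such that $N^s$ meets no box of length $L$ if $bL<s\le T$. The constant $b$ does not depend on $T/L_0$, so we may assume $bL_0\le T$.

A \emph{return at depth $n$} is a time $s>bL_n$ at which some $N^s(L_n,j)$ meets some box $N(L_n,j')$. Thus all returns exceed $T$.

\begin{lemma}\label{lem:hits}
If $u<u'$ are hit times of pieces of the same depth $n$, then $u'-u$ is either at most $bL_n$ or a return at depth $n$. A single piece of depth $n$ has $O_A(1)$ hits in any time interval of length $bL_n$.
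\end{lemma}

\begin{proof}
If $c\in N^u(L,j')\cap N^{u'}(L,j)$, then $c_{u+1}\in N(L,j')\cap N^{u'-u}(L,j)$. This is the first claim. If $j=j'$ and $s=u'-u\le bL$, then \eqref{eq:pos2} and \eqref{eq:box} give $\|sp/q\|\lesssim1/L$. There are only $O_A(1)$ such $s$.
\end{proof}

\subsection*{Step 3: Counting the pieces that are hit}
A late hit determines many digits of the angle, so it affects few rays.

\begin{lemma}\label{lem:words}
Let $N$ be a box, and let $U$ be a component of $f^{-u}(N)$ of degree at most $d$, with $u\ge1$. Let $t\in[1,2T]$ be an integer. Then the points $jp/q$ for which
\[
R_j(t)\in N^-\qquad\text{and}\qquad R_{j-u}(t+u)\in U
\]
lie in $\lesssim d$ arcs of length $\lesssim1/\min(u,q)$.
\end{lemma}

\begin{proof}
Let $L$ be the length of the box. By \eqref{eq:pos2}, we have $t\asymp L$, and the points $jp/q$ lie in an arc of length $\lesssim1/t$. So the first $2t$ digits of the angle of $R_j$ take moderately many values. Fix one of them.

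The points $R_j(t)$ now lie on an equipotential arc $\beta$ whose angles form a dyadic interval of length $2^{-2t}$. In the Siegel plane this arc has hyperbolic length $O(2^{-t})$. Since $L_{n_*}$ is large, $\beta\subset N$. So $U\cap f^{-u}(\beta)$ has at most $d$ components.

Suppose that the points for $j$ and $j'$ lie on the same component, and put $v=\min(u,q-t)$. Then $R_{j-v}(t+v)$ and $R_{j'-v}(t+v)$ lie on the same component of $f^{-v}(\beta)$. As $t+v\le m$, this component lies in the domain of the B\"ottcher coordinate, and it is again a dyadic arc. So the two angles share $v$ digits, and $\|(j-j')p/q\|\lesssim1/v\lesssim1/\min(u,q)$.
\end{proof}

\begin{lemma}\label{lem:count}
Fix $L$, a time $u$, and a set $I$ of consecutive integers. The number of $j\in I$ for which $(L,j)$ is hit at time $u$, and at most $h$ times before, is $\lesssim2^h(1+|I|/u)$.
\end{lemma}

\begin{proof}
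Only moderately many boxes of length $L$ contain $c_{u+1}$. For each of them apply Lemma~\ref{lem:words}, with $t=L$, to the component that contains $c$. Since $u\le m\lesssim q$, successive visits of $jp/q$ to an arc of length $\lesssim1/u$ are $\gtrsim u$ apart.
\end{proof}

We now describe how to cover a segment of a ray $R_j$. For an integer $t\ge L$, the segment $R_j[t,t+L]$ is mapped by $f^{t-L}$ onto the piece $(L,j+t-L)$. We associate this piece to the level interval $[t,t+L]$. Choose $\xi\in\{1,\dots,L_0\}$ uniformly at random, and start with all intervals of the grid $\xi+L_0\ZZ$ that meet the levels of the given segment. Then bisect, repeatedly, every interval whose piece belongs to a prescribed set of non-terminal pieces. Each bisection adds one interval. A given interval of length $L$ occurs with probability at most $1/L$.

For $k\ge0$, let $J(k)$ be the least $n\in[0,n_*]$ such that no depth in $[n,n_*)$ has a return $s\le2^kT$. The function $J$ is non-decreasing, and $J(0)=0$.

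Fix $0\le i\le k$ with $2^kT\le2m$. Call a non-terminal piece $(L,j)$ \emph{bad} if it has two hit times up to $2^kT$ that differ by more than $bL$. By Lemma~\ref{lem:hits}, the other non-terminal pieces have $O_A(1)$ hits up to that time. A bad piece of depth at least $J(i)$ has $O_A(2^{k-i})$ such hits, and there are no bad pieces of depth at least $J(k)$. The \emph{$(i,k)$-covering} is obtained by bisecting the bad pieces of depth less than $J(i)$.

\begin{lemma}\label{lem:cover}
For a ray segment that spans at most $2^{k+1}T$ levels, the expected number of intervals in the $(i,k)$-covering is $O_A(S(i,k))$, where
\[
S(i,k)=2^k+\sum_{h=0}^{i-1}J(h+1)\,(k-h+1)\,2^{k-h}.
\]
The expected number of those with bad pieces is $O_A((k-i+1)2^{k-i})$.
\end{lemma}

\begin{proof}
Consider a depth $n\in[J(h),n_*)$ with $h\le k$, and put $L=L_n$. For a bad piece of this depth, let $u$ be the first hit time that exceeds its earliest hit time by more than $bL$. By Lemma~\ref{lem:hits}, there are $O_A(1)$ hits before $u$, and $u>2^hT$.

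By the same lemma, each interval $(v2^hT,(v+1)2^hT]$ contains at most $bL+1$ hit times of pieces of depth $n$. The relevant indices $j$ range over $O(2^kT)$ consecutive integers. So by Lemma~\ref{lem:count}, the number of relevant $j$ with $(L,j)$ bad is
\[
O_A\Bigl(\,\sum_{v=1}^{2^{k-h}}L\,\frac{2^kT}{v2^hT}\Bigr)=O_A\bigl(L\,(k-h+1)2^{k-h}\bigr).
\]
Each of them occurs with probability at most $1/L$. Summing over the depths $n\in[J(h),J(h+1))$ and over $h<i$ gives the first claim. Taking $h=i$ and $n=J(i)$ gives the second.
\end{proof}

\subsection*{Step 4: Deep returns take a long time}
A return at large depth forces a ray to travel far from the curve $y=0$, and this needs many pieces.

\begin{lemma}\label{lem:J}
If $2^kT\le2m$, then $J(k)=O_A(2^{3k/2})$.
\end{lemma}

\begin{proof}
Let $k_0\ge1$ be a constant to be chosen, and let $i=\max(k-k_0,0)$. We claim that
\begin{equation}\label{eq:rec}
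J(k)\le C_1S(i,k)+C_2,
\end{equation}
where $C_1$ depends only on $A$, and $C_2$ only on $A$ and $k_0$. This implies the lemma. Indeed, suppose that $J(h)\le C_32^{3h/2}$ for all $h<k$. Then
\[
S(i,k)\le2^k+3C_32^{3k/2}\sum_{d>k_0}(d+1)2^{-d/2}.
\]
Choose $k_0$ so that the last sum is at most $1/(6C_1)$. Then the induction works with $C_3=2(C_1+C_2)$.

We prove \eqref{eq:rec}. Since $J(i)\le S(i,k)$, we may assume that $n=J(k)-1$ exceeds $J(i)$ by a large constant $n_0=n_0(A)$. Put $L=L_n$. By the definition of $J$, there are a time $s\in(T,2^kT]$ and a point
\[
z\in N^s(L,j)\cap N(L,j').
\]
Let $R=R_{j-s}$, and take the $(i,k)$-covering of $R[T/2,L+s]$. All its pieces have length $L'\ge2^{n_0}L$; in particular, none is terminal. Each segment of the covering is the pullback of a piece by some time $s'\in[T/4,s]$. Let $E$ be the corresponding component of $f^{-s'}(N^-)$, where $N$ is the box of that piece.

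We have $E\subset N^{s'}\subset V$, where $V=V_{T/4}$. By Lemma~\ref{lem:degree}, the hyperbolic diameter of $E$ in $V$ is $O_A(1)$ if the piece is not bad. Otherwise it is bounded in terms of $A$ and $k_0$.

One of the sets $E$ contains $z$. To see this, consider the interval that contains the level $L+s$, with its length $L'$ and its time $s'$. Then $L'-L\le s-s'\le2L'$. The set $N^{s-s'}(L,j)$ meets the segment of the piece of this interval. By \eqref{eq:box}, its image under $\Psi$ has diameter $O_A(2^{-\kappa n_0}/L')$. So for large $n_0$ it lies in the domain $N^-$ of that piece, and $N^s(L,j)\subset E$.

The sets $E$ thus form a chain from $R(T/2)$ to $z$. Taking expectations and using Lemma~\ref{lem:cover}, we find that $\dist_V(R(T/2),z)$ is bounded by an expression as on the right side of \eqref{eq:rec}.

For a lower bound, use the point $e=R(T/4)\in\partial V$. By \eqref{eq:pos2}, we have $|\Psi(R(T/2))-\Psi(e)|\lesssim1/T$. Since $z$ lies in a box of depth $n\ge n_0$, we have $|\Psi(z)-\Psi(e)|\gtrsim2^n/T$. The domain $V$ is simply connected, so its hyperbolic density at $w$ is at least $1/(2|w-e|)$. By quasisymmetry,
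\[
\dist_V(R(T/2),z)\ge\frac12\log\frac{|z-e|}{|R(T/2)-e|}\ge\frac nC-C
\]
with $C=C(A)$. This proves \eqref{eq:rec}.
\end{proof}

\subsection*{Step 5: Length and area in the torus}
The \emph{size} of a piece is
\[
d(L,j)=\diam\Gamma_j[L,2L].
\]
It depends only on $L$ and on $j$ modulo $q$. The boxes of different pieces may overlap in the torus. The substitute for disjointness is that a box contains no point of level $1$ or less.

\begin{lemma}\label{lem:torus}
Let $\mathcal P$ be a set of pieces $(L,j)$, with $j\in\ZZ/q\ZZ$, each of which has at most $h$ hits in total. Then for all $r>0$,
\[
\sum_{(L,j)\in\mathcal P,\ d(L,j)>r}\frac1L\le C\,\frac{|\im\theta|}{r^2},
\]
where $C=C(A,h)$. If $h=0$ and all pieces have the same length, then $C$ is moderate.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' refers to constants of the kind claimed for $C$. Fix an integer $u>m$. For a piece in $\mathcal P$, all further pullbacks of $U=N^u$ along the ray are univalent and avoid $\alpha$. They are uniformly bounded and converge to $\alpha$ on a ray segment, hence locally uniformly. So $F$ has a univalent inverse branch $g$ on $U$ that sends $R_{j-u}(L+u)$ to $\Gamma_{j-u}(L+u)$.

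Put $W=g(U)+u\theta$ and $w=\Gamma_j(L)$. Then $F\colon W\to N$ is proper of degree at most $2^h$, and $W$ contains $\Gamma_j[L,2L]$. By Lemma~\ref{lem:degree} and the Koebe theorem, $d(L,j)$ is at most a bounded multiple of $\dist(w,\partial W)$.

It therefore suffices to consider, for each $\rho>0$, the pieces with $\rho\le\dist(w,\partial W)<2\rho$, and to show that their weights $1/L$ add up to at most a bounded multiple of $|\im\theta|/\rho^2$. By the Schwarz lemma there is a $\nu\in(0,1/2)$ with $\nu\gtrsim1$ such that $F$ maps the disk of radius $\nu\rho$ about $w$ into $N^-$. Take the disks of radius $\nu\rho/2$ about the points $w$, with weights $1/L$, and all their translates by $\ZZ+\theta\ZZ$. We show that they cover each point of the plane with bounded total weight. Integration over the torus then completes the proof.

Among the disks that contain a given point, choose one with the largest $L$, and translate so that its center is $w$. Let another one belong to the piece $(L',j')$ and have center $w'+v$, where $v\in-k\theta+\ZZ$. Then $W'+v$ contains the disk $\Delta$ of radius $\rho/2$ about $w$. By \eqref{eq:lifts},
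\begin{gather*}
F(w-v)=R_{j+k}(L-k)\in N(L',j'),\\
F(w'+v)=R_{j'-k}(L'+k)\in N^-(L,j).
\end{gather*}
Boxes lie in $V_1$, so $|k|<L$, and $t=L'+k$ lies in $[1,2L]$. By \eqref{eq:pos2}, $t\asymp L$.

Next, $L/L'$ is bounded. This is trivial if all lengths are equal, and for $k<0$ it follows from $t\asymp L$. For $k\ge0$ we have
\[
N^k(L',j')=F(W'+v)\supset F(\Delta).
\]
The hyperbolic diameter of $\Delta$ in $W$ is bounded below. By Lemma~\ref{lem:degree}, so is $L\diam\Psi(F(\Delta))$. Now \eqref{eq:box} bounds $(L'/L)^\kappa$ from below.

So the number of possible pairs $(L',k)$ is a bounded multiple of $L$. Fix one of them. Since $w'+v\in W$, we have $R_{j'-k-u}(t+u)\in U$. As $u>q$, Lemma~\ref{lem:words} leaves boundedly many values of $j'$ modulo $q$. For each of these there are at most $2^h$ choices of $v$, because all the points $w'+v\in W$ have the same image under $F$. The total weight is therefore bounded.
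\end{proof}

\subsection*{Step 6: Proof of Proposition~\ref{prop:main}}
Choose $k$ with $m\le2^kT<2m$, so that $2^k\asymp K$. Take the $(k,k)$-covering of $R_0[q,2q]$. By Lemmas~\ref{lem:cover} and~\ref{lem:J}, the expected number of intervals is
\[
M=O_A(K^{3/2}).
\]
Each of its pieces is terminal or has $O_A(1)$ hits in total. By \eqref{eq:lifts}, the sum of their sizes is at least $|q\theta-p|$.

A terminal piece consists of moderately many unit segments. So by Lemma~\ref{lem:PLY} and Cauchy--Schwarz, the expected sum of the sizes of the terminal pieces is $\lesssim\sqrt{M|\im\theta|}$.

The expected number of times that a piece $(L,j)$ with $j\in\ZZ/q\ZZ$ is used is at most $2/L$. By Lemma~\ref{lem:torus}, the expected sum of the sizes of the non-terminal pieces is at most
\begin{equation}\label{eq:int}
\int_0^\infty\min\Bigl(M,\frac{2C|\im\theta|}{r^2}\Bigr)\,dr=2\sqrt{2CM|\im\theta|}.
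\end{equation}
Hence $q^2|\theta-p/q|^2=O_A(K^{3/2})\,|\im\theta|$. Since $|\im\theta|\le|\theta-p/q|$, we obtain
\[
K^2\asymp q^2\eps\le q^2|\theta-p/q|+2=O_A(K^{3/2}).
\]
Thus $K=O_A(1)$, which proves the proposition.\qed

\subsection*{Surrounding the limbs}
The proposition determines the speed at which parameter rays land.

\begin{theorem}\label{th:pararay}
Let $\varphi$ be irrational of type $A$. For $t\ge2$, the point $c$ of level $t$ on the parameter ray at angle $\vartheta(\varphi)$ satisfies
\[
\frac\delta{2\pi t^2}\le|\theta(c)-\varphi|=O_A(t^{-2}).
\]
\end{theorem}

\begin{proof}
The lower bound is Theorem~\ref{th:escape}. For the upper bound we may assume that $t$ exceeds a large moderate constant. Let $p/q$ and $p'/q'$ be the consecutive convergents of $\varphi$ with $q\le t<q'$; then $q'\le(A+1)q$. Every fraction strictly between $p/q$ and $\varphi$ has denominator at least $q+q'$. By \eqref{eq:stair}, the distance from $\vartheta(\varphi)$ to the nearer angle of the $p/q$-wake is at most
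\[
\sum_{n\ge q+q'}\frac n{2^n-1}\le2^{-t}.
\]
So an equipotential arc of angular width at most $2^{1-t}$ joins $c$ to a test parameter $c'$ for $p/q$. This arc has hyperbolic length $O(1)$ in $\CC\sm(\MM\cup[1/4,\infty))$. Since $\theta$ maps this domain to the lower half-plane, $|\theta(c)-\theta(c')|=O(|\im\theta(c')|)$. Now apply Proposition~\ref{prop:main} to $c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limbs}]
We may assume that $1/\eps$ exceeds a large moderate constant. Let $\varphi=[0;a_1,a_2,\dots]$, with convergents $p_k/q_k$. The numbers $[0;a_1,\dots,a_k,a_{k+1}+2,1,1,\dots]$ have type $A+2$ and distance $\asymp q_k^{-2}$ from $\varphi$, and they lie on alternating sides of $\varphi$. Choose two of them, $\varphi^-<\varphi<\varphi^+$, with $\eps<|\varphi^\pm-\varphi|\lesssim\eps$.

There is a $t\asymp\eps^{-1/2}$ such that all fractions in $[\varphi^-,\varphi^+]$ have denominator at least $2t$. By \eqref{eq:stair}, $\vartheta(\varphi^+)-\vartheta(\varphi^-)\le2^{-t}$. We form a Jordan curve from
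\begin{itemize}
\item the parts of level at least $t$ of the parameter rays at angles $\vartheta(\varphi^\pm)$, which land at $c(\varphi^\pm)$ by Theorem~\ref{th:pararay};
\item the short equipotential arc of level $t$ between these rays;
\item the image under $\theta\mapsto c(\theta)$ of the upper semicircle over $[\varphi^-,\varphi^+]$.
\end{itemize}
The equipotential arc has hyperbolic length $O(1)$. So by Theorem~\ref{th:pararay}, the whole curve lies within distance $O_A(\eps)$ of $c(\varphi)$.

Let $|p/q-\varphi|\le\eps$. A parameter ray that lands at $c(p/q)$ crosses the curve exactly once, so $c(p/q)$ lies inside it. The limb $\LL_{p/q}$ is connected and disjoint from the curve, so it lies inside as well. This proves Theorem~\ref{th:limbs} and the Main Theorem.
\end{proof}

\section{Generalization}\label{sec:general}

In Section~\ref{sec:proof} we lost control of the dependence on $A$ in two places: through the estimates involving $\kappa$, and through the degrees of pieces that are hit. Both can be avoided by bisecting more often.

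\begin{proof}[Proof of Theorem~\ref{th:most}]
The lower bound is Corollary~\ref{cor:lower}. In the setting of Proposition~\ref{prop:main}, cover $R_0[q,2q]$ by bisecting \emph{every} non-terminal piece that is hit at some time.

All returns exceed $T$. So by Lemma~\ref{lem:hits}, each interval $(vT,(v+1)T]$ contains at most $bL+1$ hit times of pieces of length $L$. Apply Lemma~\ref{lem:count} with $h=0$ to the first hit of each piece. The number of relevant $j$ for which $(L,j)$ is hit is then
\[
\lesssim\sum_{1\le v\le m/T}L\,\frac q{vT}\lesssim LK\log q .
\]
There are $O(\log q)$ depths, so the expected number of intervals is $M\lesssim K(\log q)^2$.

The non-terminal pieces of this covering have no hits. We apply the last assertion of Lemma~\ref{lem:torus} to each length separately, and obtain \eqref{eq:int} with $C\lesssim\log q$. As in Step 6, this gives $K^2\lesssim K(\log q)^3$, that is,
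\[
|\theta(c)-\varphi|\lesssim(\log q)^6/q^2 .
\]
The deductions of Theorems~\ref{th:pararay} and~\ref{th:limbs} from Proposition~\ref{prop:main} involve only moderate constants. They now give the bounds $\lesssim(\log t)^6/t^2$ and $\lesssim\eps|\log\eps|^6$, for $\eps\le1/4$. Taking $\eps=q^{-2}$ proves the upper bound.

It remains to count the fractions with $q\le Q$ that are not of type $A$. Each of them has a convergent $p'/q'$ with $0<|p/q-p'/q'|<1/(Aq'^2)$. Fractions with denominators at most $Q$ are $Q^{-2}$-separated, so each $p'/q'$ accounts for at most $2Q^2/(Aq'^2)$ of them. The sum over all $p'/q'$ is $O(Q^2\log Q/A)$. Take $A=(\log Q)^2$, and discard also the $O(Q)$ fractions with $q\le\sqrt Q$. For all other fractions, both bounds in the theorem are $q^{o(1)}$.
\end{proof}

\begin{remark*}
We have not proved Milnor's conjecture with a single constant for all $p/q$. Our estimates give nothing new if a partial quotient is as large as a power of $q$, because the distortion of $\psi$ is then too large. The uniform bounds for neutral polynomials in \cite{DL2,DLi} are natural candidates to replace Theorem~\ref{th:siegel}. One would also have to follow the rays through long parabolic passages, as is done in \cite{Ka1} for continued fractions of bounded length.
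\end{remark*}

\end{document}
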